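\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}{Open Problem}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\Chain}{\mathsf{Chain}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{No Quadratic Quantum Speedup\\ for Dynamic Programming over Subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
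We prove that dynamic programming over subsets has no black-box quadratic quantum speedup. Specifically, deciding whether a subgraph of the directed $n$-dimensional hypercube has a path from $0^n$ to $1^n$ requires $\Omega(2^{(1/2+\varepsilon)n})$ quantum queries, with $\varepsilon=1/40000$. Ambainis et al.~[SODA'19] introduced this problem and proved a lower bound of $2^{n/2}$, up to polynomial factors. That bound is the limit of the adversary method with nonnegative weights, and it remained open whether it is tight.

The proof constructs a set system in which detecting a maximal chain takes polynomially more queries than the square root of the size of the system. It then packs randomly relabeled copies of this system into the middle levels of the hypercube. The same argument rules out a quadratic speedup on the lattice $\{0,\ldots,d\}^n$ for every fixed $d$.
\end{abstract}

\section{Introduction}

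\emph{Dynamic programming over subsets}~\cite{Bellman,HeldKarp} finds an optimal ordering of $n$ elements in $O^*(2^n)$ time,\footnote{We use $O^*(\cdot)$ and $\Omega^*(\cdot)$ to hide polynomial factors. Logarithms are binary, and quantum algorithms err with probability at most $1/3$.} provided that the cost of each step is determined by the set of elements placed so far and a few of the most recent ones. It applies to \textsc{Cutwidth}, \textsc{Directed Feedback Arc Set}, \textsc{Optimal Linear Arrangement} and many other problems~\cite{Bodlaender,KP}, and it needs only black-box access to the costs.

Two other general techniques for hard problems, exhaustive search and backtracking, can be sped up quadratically on a quantum computer~\cite{Grover,Montanaro}. To study whether the same is true of dynamic programming, Ambainis, Balodis, Iraids, Kokainis, Pr\=usis and Vihrovs isolated the following query problem.

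\begin{definition}[\cite{ABIKPV}]
The \emph{directed hypercube} has vertex set $2^{[n]}$ and an arc from $A$ to $A\cup\{i\}$ whenever $i\notin A$. In \textsc{Path in the Hypercube} we are given query access to a subset of the arcs, and have to decide whether it contains a directed path from $\emptyset$ to $[n]$.
\end{definition}

They showed that the quantum query complexity of this problem is $O^*(1.817^n)$ and $\Omega^*(2^{n/2})$. The lower bound is the cost of unstructured search over the vertices, so these results leave the following question.

\begin{problem}[cf.~\cite{ABIKPV}]\label{op}
Can \textsc{Path in the Hypercube} be solved with $2^{n/2+o(n)}$ quantum queries?
\end{problem}

\paragraph{Upper Bounds.}
The algorithm of~\cite{ABIKPV} has been extended to the lattices $\{0,\ldots,d\}^n$ by Glos, Kokainis, Mori and Vihrovs~\cite{GKMV}, and to limited memory by Caroppo, Vihrovs, Zajakina and Zajakins~\cite{CVZZ}. Dallant~\cite{Dallant} recently lowered the upper bound to $1.784^{n+o(n)}$; see also Miyamoto~\cite{Miyamoto} for further algorithmic work. To the best of our knowledge, the exponent in the lower bound has not been improved.

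\paragraph{Obstacles to a Better Lower Bound.}
A yes-instance is certified by $n$ arcs. By the certificate barrier~\cite{SpalekSzegedy,Zhang}, the adversary method with nonnegative weights therefore cannot prove more than $O^*(2^{n/2})$. A proof must also use the directions of the arcs, because $O^*(2^{n/2})$ queries suffice to distinguish a yes-instance from one in which $\emptyset$ and $[n]$ lie in different undirected components~\cite{BelovsReichardt}. Finally, it is not enough to embed a hard function with short certificates. The hardness of the function has to exceed the square root of the size of the \emph{graph} that computes it, and that graph may be much larger than the number of variables.

\subsection*{Our results}

We answer Open Problem~\ref{op} in the negative. It is convenient to query vertices instead of arcs. A \emph{maximal chain} of a set system $\cA\subseteq 2^{[M]}$ is a sequence of members $\emptyset=A_0\subsetneq A_1\subsetneq\cdots\subsetneq A_M=[M]$. Let $\Chain_{\cA}$ be the Boolean function that takes the indicator vector of a subfamily $\cF\subseteq\cA$ and tells whether $\cF$ has a maximal chain. We write $Q(f)$ for the quantum query complexity of $f$.

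Our proof compares two parameters of a set system.

\begin{definition}[Thickness and hardness]\label{def:hard}
The \emph{thickness} of $\cA\subseteq 2^{[M]}$ is the largest number of members of $\cA$ that have the same cardinality. We call $\cA$ \emph{$H$-hard} if it has a nonempty collection $\cC$ of maximal chains with the following property: every $\cB\subseteq\cA$ that contains at least three quarters of the chains in $\cC$ satisfies $Q(\Chain_{\cB})\geq H$.
\end{definition}

The first step shows that the ratio between hardness and the square root of thickness carries over to the whole hypercube.

\begin{restatable}{lemma}{lemPacking}\label{lem:packing}
Let $\cA\subseteq 2^{[M]}$ be $H$-hard and have thickness at most $N$. Let $n\geq M$, and suppose that $\beta:=\binom{n}{\lfloor (n-M)/2\rfloor}$ is at least $8(n+1)^2N$. Then
\[
Q(\Chain_{2^{[n]}})=\Omega\left(\frac{H}{\sqrt N}\cdot\frac{\sqrt\beta}{n}\right).
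\]
\end{restatable}

If $M=\gamma n$, then $\beta=2^{(1-O(\gamma^2))n}$. The loss in the exponent is quadratic in $\gamma$, so any gain that is linear in $\gamma$ outweighs it for small $\gamma$. We thus need set systems for which $H/\sqrt N$ is exponential in $M$. Constructing them takes up most of the paper.

\begin{restatable}{lemma}{lemConstruction}\label{lem:construction}
For every integer $k\geq2$ there is a set system on $81k+O(\log k)$ elements that has thickness at most $2^{27k}$ and is $\Omega(2^{14k}/\sqrt{k})$-hard.
\end{restatable}

The two lemmas together give the following.

\begin{restatable}[Main theorem]{theorem}{thmMain}\label{thm:main}
Let $\varepsilon=1/40000$. Both $\Chain_{2^{[n]}}$ and \textsc{Path in the Hypercube} require $\Omega(2^{(1/2+\varepsilon)n})$ quantum queries.
\end{restatable}

In particular, the bound holds for minimizing $\sum_j c(\{\sigma_1,\ldots,\sigma_j\})$ or $\max_j c(\{\sigma_1,\ldots,\sigma_j\})$ over all permutations $\sigma$, given an oracle for $c\colon 2^{[n]}\to\{0,1\}$.

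Our argument also covers the problem of~\cite{GKMV}. There the vertex set is $\{0,\ldots,d\}^n$, an arc increases one coordinate by one, and we look for a path from $0^n$ to $d^n$ in a given subgraph.

\begin{restatable}{theorem}{thmLattice}\label{thm:lattice}
For every fixed $d\geq1$, the path problem on $\{0,\ldots,d\}^n$ requires
$\Omega\big((d+1)^{n/2}\cdot 2^{n/(20000(d+1))}\big)$ quantum queries.
\end{restatable}

The set system of Lemma~\ref{lem:construction} encodes a search problem in an affine plane: find an open point that lies on a marked red line and on a marked blue line. We mark lines at random, and close exactly those points that would otherwise be solutions. Reopening one of them creates a solution, which is hidden among the many points that were open already.

\subsection*{Related Work}

\paragraph{Relabeled Set Systems.}
Ameli, Nederlof and Wang~\cite{ANW} and Dallant and Kozma~\cite{DK} obtain space-time tradeoffs from small set systems with many maximal chains; see also~\cite{ADKY}. The technique of taking many randomly relabeled copies of one set system, which we use in Lemma~\ref{lem:packing}, appears in~\cite{ANW}. There the copies cover all maximal chains, whereas ours have to be almost disjoint.

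\paragraph{Hard Functions with Short Certificates.}
Element distinctness~\cite{AaronsonShi} and $k$-sum~\cite{BelovsSpalek} are harder than the certificate barrier, and Sherstov~\cite{Sherstov} constructs constant-width DNFs of nearly linear approximate degree. These bounds are in terms of the number of variables, and we do not know how to compute the functions by small enough graphs. Childs, Kimmel and Kothari~\cite{CKK} prove lower bounds for formulas with shared inputs and for Boolean matrix product verification. Our point variables likewise hold claimed values of gates that share inputs.

\paragraph{Negative-Weight Adversaries.}
We use the adversary bound of H{\o}yer, Lee and \v{S}palek~\cite{HLS}. Weighting an adversary matrix by a slowly decreasing function of the Fourier support is a technique of Belovs~\cite{Belovs}, developed further in~\cite{BelovsSpalek,BelovsRosmanis}. Reading the Fourier support as a record of the queries is due to Zhandry~\cite{Zhandry}, and Hamoudi and Magniez~\cite{HM} do this for biased bits. The constructions in~\cite{Belovs,BelovsSpalek,BelovsRosmanis} use large alphabets and almost uniform no-instances. Our variables are bits, and in a no-instance some of them are determined by the others.

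\subsection*{Organization}
Section~\ref{sec:packing} proves Lemma~\ref{lem:packing} and derives both theorems from Lemma~\ref{lem:construction}. Section~\ref{sec:construction} reduces Lemma~\ref{lem:construction} to the existence of an adversary matrix, which Section~\ref{sec:adversary} provides. Section~\ref{sec:conclusion} discusses what remains open.

\section{From Hard Set Systems to Query Lower Bounds}\label{sec:packing}

We first state the facts about quantum queries that we rely on. An \emph{adversary matrix} for a nonconstant function $f\colon\{0,1\}^m\to\{0,1\}$ is a nonzero real matrix $\Gamma$ with rows indexed by $f^{-1}(1)$ and columns indexed by $f^{-1}(0)$. Let $\Delta_i$ be the $0/1$ matrix that indicates whether the row and the column differ in variable $i$. For costs $c_1,\ldots,c_m>0$, put
\[
\Adv_c(f):=\max_\Gamma\,\min_i\frac{c_i\|\Gamma\|}{\|\Gamma\circ\Delta_i\|},
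\]
where $\circ$ is the entrywise product and $\|\cdot\|$ is the spectral norm. We omit $c$ if all costs are $1$.

\begin{theorem}[\cite{HLS,Reichardt}]\label{thm:adv}
Let $f,g_1,\ldots,g_m$ be nonconstant Boolean functions, where $f$ has $m$ variables and the $g_i$ have disjoint sets of variables. Then $Q(f)=\Theta(\Adv(f))$, and
\[
\Adv\big(f(g_1,\ldots,g_m)\big)\geq\Adv_c(f)\qquad\text{for }c_i=\Adv(g_i).
\]
Moreover, $\Adv(\OR_m)=\sqrt m$.
\end{theorem}

It follows that the disjunction of $m$ functions on disjoint variables, each of complexity at least $H$, has complexity $\Omega(H\sqrt m)$.

\lemPacking*
\begin{proof}
Let $m=\lfloor(n-M)/2\rfloor$, and fix a set $C\subseteq[n]\setminus[M]$ of size $m$. Let $t=\lfloor\beta/(8(n+1)^2N)\rfloor\geq1$, and let $\pi_1,\ldots,\pi_t$ be independent uniform permutations of $[n]$. The \emph{$i$-th copy} of $\cA$ consists of the sets $\pi_i(C\cup A)$ for $A\in\cA$. Their sizes lie between $m$ and $m+M\leq n-m$, and each such level of $2^{[n]}$ has at least $\beta$ sets. Hence a fixed subset of $[n]$ belongs to a given copy with probability at most $N/\beta$.

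Let $\cB_i$ consist of those $A\in\cA$ for which $\pi_i(C\cup A)$ has Hamming distance at least $2$ from all sets of all other copies. Let $\cC$ be as in Definition~\ref{def:hard}. A chain in $\cC$ has at most $n+1$ sets, and $n+1$ sets lie within distance $1$ of any given set. Conditioning on $\pi_i$, we see that the chain fails to lie in $\cB_i$ with probability at most $(n+1)^2tN/\beta\leq1/8$. By Markov's inequality, $\cB_i$ contains at least three quarters of $\cC$ with probability at least $1/2$. We can therefore fix the permutations so that this holds for all $i$ in a set $J$ of size at least $t/2$.

Given families $\cF_i\subseteq\cB_i$ for $i\in J$, define
\[
\cF:=\{X\subseteq[n]: |X|<m\text{ or }|X|>m+M\}\ \cup\ \bigcup_{i\in J}\{\pi_i(C\cup A):A\in\cF_i\}.
\]
A maximal chain of some $\cF_i$ extends to a maximal chain of $\cF$. Conversely, consecutive sets in a maximal chain of $\cF$ are at distance $1$. Its sets of sizes $m,\ldots,m+M$ thus all come from the same copy, and give a maximal chain of one $\cF_i$.

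Each membership bit of $\cF$ is either a constant or a membership bit of some $\cF_i$. So $\Chain_{2^{[n]}}$ is at least as hard as $\bigvee_{i\in J}\Chain_{\cB_i}$, which requires $\Omega(H\sqrt t)$ queries.
\end{proof}

\thmMain*
\begin{proof}
Take the set system of Lemma~\ref{lem:construction} with $k=\lfloor n/10^4\rfloor$, so that $M=0.0081n+O(\log n)$ and $N=2^{27k}$. The binary entropy function satisfies $h(1/2-\delta)\geq1-3\delta^2$ for $0\leq\delta\leq0.09$. Here $\delta=0.00405+o(1)$, and $3\cdot0.00405^2<0.0000493$. Thus $\beta\geq2^{(1-0.0000493)n}$ for large $n$. Lemma~\ref{lem:packing} applies and gives
\begin{equation}\label{eq:final}
Q(\Chain_{2^{[n]}})=\Omega^*\big(2^{k/2}\sqrt\beta\big)=\Omega^*\big(2^{0.5000253n}\big).
\end{equation}
To pass to \textsc{Path in the Hypercube}, keep an arc if and only if both its endpoints are in $\cF$. An arc query can then be answered with $O(1)$ queries to $\cF$.
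\end{proof}

\thmLattice*
\begin{proof}
By discarding at most $d$ coordinates we may assume that $n=(d+1)r$ for an integer $r$. Take $\cA$ from Lemma~\ref{lem:construction} with $k=\lfloor2r/10^4\rfloor$, and put $m=\lfloor(2r-M)/2\rfloor$. Fix a vertex $a$ with $m$ coordinates equal to $1$, with $2r-m$ coordinates equal to $0$, and with $r$ coordinates of each other value. Identify $[M]$ with some of its zero coordinates, and represent $A\in\cA$ by the vertex $a+\mathbf 1_A$.

Under permutations of the coordinates, sets of different sizes are represented in different orbits. Each of these orbits has size at least
\[
\beta':=\frac{n!}{(r!)^{d-1}(2r)!}\binom{2r}{m}=\Omega^*\left((d+1)^n\,4^{-r}\binom{2r}{m}\right).
\]
Repeat the proof of Lemma~\ref{lem:packing} with coordinate sums in place of cardinalities, with $\ell_1$-distance in place of Hamming distance, and with $t=\lfloor\beta'/(8(2n+1)^2N)\rfloor$. The last change is needed because up to $2n+1$ vertices now lie within distance $1$ of a vertex. We get the lower bound $\Omega^*(2^{k/2}\sqrt{\beta'})$. By the calculation in~\eqref{eq:final}, with $2r$ in place of $n$, this is $\Omega^*((d+1)^{n/2}\,2^{0.0000506r})$.
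\end{proof}

\section{Construction of a Hard Set System}\label{sec:construction}

Subsection~\ref{sec:lines} defines a Boolean function and states a lower bound for it. Subsection~\ref{sec:encoding} encodes the function by a set system. For the rest of the paper, fix $k\geq2$ and put
\[
\kappa=2^k,\qquad K=\kappa^3,\qquad q=\kappa^{12}.
\]

\subsection{A Search Problem on Points and Lines}\label{sec:lines}

Fix a set $I\subseteq\mathbb F_q$ of size $K$. The \emph{points} are the elements of $W=I\times\mathbb F_q$. The \emph{lines} are the sets $\{(i,ai+b):i\in I\}$ for $a,b\in\mathbb F_q$. Split the slopes $a$ into two halves. This splits the lines into a set $U$ of \emph{red} lines and a set $V$ of \emph{blue} lines, each of size $q^2/2$. Write $U_w$ and $V_w$ for the red and the blue lines through a point $w$.

We use three properties of this structure. Every line has $K$ points, we have $|U_w|=|V_w|=q/2$ for all $w$, and two distinct lines share at most one point.

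Let $E=\{(u,w,v): w\in W,\ u\in U_w,\ v\in V_w\}$. For nonempty $E'\subseteq E$, define
\[
f_{E'}(x,y,z):=\bigvee_{(u,w,v)\in E'}x_u\wedge z_w\wedge y_v,\qquad x\in\{0,1\}^U,\ y\in\{0,1\}^V,\ z\in\{0,1\}^W.
\]
A line is \emph{marked} if its variable is $1$. A point is \emph{open} if its variable is $1$, and \emph{closed} otherwise. The next lemma is proved in Section~\ref{sec:adversary}.

\begin{restatable}{lemma}{lemAdversary}\label{lem:adversary}
If $|E'|\geq|E|/2$, then $f_{E'}$ has an adversary matrix $\Gamma$ with $\|\Gamma\|^2=\Omega(Kq)$ such that
\[
\|\Gamma\circ\Delta_\ell\|^2=O(k\kappa^2/q)\ \text{ for every line }\ell,\qquad
\|\Gamma\circ\Delta_w\|^2=O(k/\kappa)\ \text{ for every point }w.
\]
\end{restatable}

Let $g_{E'}$ be obtained from $f_{E'}$ by replacing every line variable with an OR of $K/2$ new variables, and every point variable with an OR of $q/2$ new variables. If $|E'|\geq|E|/2$, then Theorem~\ref{thm:adv} and Lemma~\ref{lem:adversary} give
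\begin{equation}\label{eq:g}
Q(g_{E'})^2=\Omega\left(\min\left\{\frac{K\cdot Kq}{k\kappa^2/q},\ \frac{q\cdot Kq}{k/\kappa}\right\}\right)=\Omega(\kappa^{28}/k).
\end{equation}
On the other hand, there are only $Kq^2=\kappa^{27}$ point-line incidences, and $g_{E'}$ has $O(\kappa^{27})$ variables.

\subsection{Encoding the Problem by Maximal Chains}\label{sec:encoding}

\lemConstruction*
\begin{proof}
The ground set is a disjoint union of six \emph{registers} $Z_1,\ldots,Z_6$, which hold values from $U$, $[K]$, $W$, $[q]$, $V$ and $[K]$, respectively. The values of $Z_i$ are encoded by distinct subsets of $Z_i$ of size $|Z_i|/2$, and $|Z_i|$ is the least even number that allows this. The number of elements is thus
\[
(24+3+15+12+24+3)k+O(\log k)=81k+O(\log k).
\]
We grow a set from $\emptyset$ by two operations. To \emph{write} a value into an empty register is to add the elements of its code. To \emph{fill} a register is to add its remaining elements. In both cases elements are added one at a time, following a fixed order of the ground set.

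A \emph{route} is a tuple $(u,a,w,b,v,c)$ with $(u,w,v)\in E$, $a,c\in[K]$ and $b\in[q]$. It defines a maximal chain in five stages.
\begin{center}
\begin{tabular}{cclc}
Stage & Label & First write & Then fill\\\hline
1 & $(u,a)$ & $u$ into $Z_1$ and $a$ into $Z_2$ & $Z_2$\\
2 & $(u,w)$ & $w$ into $Z_3$ & $Z_1$\\
3 & $(w,b)$ & $b$ into $Z_4$ & $Z_4$\\
4 & $(w,v)$ & $v$ into $Z_5$ & $Z_3$\\
5 & $(v,c)$ & $c$ into $Z_6$ & $Z_6$ and $Z_5$
\end{tabular}
\end{center}
Let $\cC$ be the collection of these chains, and let $\cA$ consist of all sets that occur in them. The sets visited during a stage depend only on the label of that stage, and their sizes do not depend on the route at all. Each stage has at most $Kq^2$ labels, so $\cA$ has thickness at most $2^{27k}$.

The set reached in a stage after writing and before filling is the \emph{checkpoint} of the label. It determines the label. Every member of $\cA$ that has the size of a checkpoint is a checkpoint, so every maximal chain of $\cA$ contains one checkpoint of each stage. Codes in the same register are incomparable unless they are equal. Consecutive checkpoints of the chain therefore agree on $Z_1$, $Z_3$, $Z_3$ and $Z_5$, respectively. Hence their five labels are those of a single route.

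Now let $\cB\subseteq\cA$ contain at least three quarters of $\cC$. Call a label \emph{intact} if all sets of its stage lie in $\cB$. Call $u\in U$ \emph{rich} if at least half of its stage-1 labels are intact. Define rich points and rich blue lines in the same way, using stages 3 and 5. Let $E'$ consist of the triples $(u,w,v)\in E$ for which $u$, $w$ and $v$ are rich and the labels $(u,w)$ and $(w,v)$ are intact. For a triple outside $E'$, more than half of its $K^2q$ routes have a chain that is not contained in $\cB$. Thus $|E'|\geq|E|/2$.

For each rich $u\in U$, assign the $K/2$ variables of $g_{E'}$ that replace $x_u$ to distinct intact labels $(u,a)$. Do the same for rich points and rich blue lines. Given an input of $g_{E'}$, obtain $\cF$ from $\cB$ by deleting
\begin{itemize}
\item the checkpoints of stages 2 and 4 whose labels are not intact, and
\item the checkpoints of stages 1, 3 and 5 whose labels are not assigned a variable of value $1$.
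\end{itemize}
If $g_{E'}=1$, then some route has five intact labels whose checkpoints all survive, and its chain lies in $\cF$. Conversely, the checkpoints of a maximal chain of $\cF$ describe a route. Its triple is in $E'$ and its three variables are $1$, so $g_{E'}=1$. Hence $Q(\Chain_\cB)=\Omega(Q(g_{E'}))$, and the lemma follows from~\eqref{eq:g}.
\end{proof}

\section{An Adversary Matrix for Points and Lines}\label{sec:adversary}

It remains to prove the following.

\lemAdversary*

Subsection~\ref{sec:inputs} describes the hard inputs, and Subsection~\ref{sec:matrix} defines $\Gamma$. The effect of a query splits into two terms, which we bound in Subsections~\ref{sec:mismatch} and~\ref{sec:drift}. We use the parameters
\[
p=1/q,\qquad s=\sqrt{p/(1-p)},\qquad \tau=\kappa^2,\qquad D=\kappa^8,\qquad \Lambda=\log(8Kq)=O(k).
\]
Note that $s^2\leq2/q$.

\subsection{Warm-up: The Hard Inputs}\label{sec:inputs}

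For a marking $(x,y)$ of the lines, let $z(x,y)$ close exactly the points that lie on marked lines of both colours. Then $(x,y,z(x,y))$ is a no-instance, which we denote simply by $(x,y)$.

Let $e=(u,w,v)\in E'$, and let $(x',y')$ be a marking of the lines that avoid $w$. Mark $u$ and $v$ in addition, and no other line through $w$. Close points by the rule above, but leave $w$ open. This is a yes-instance, which we denote by $(e,x',y')$. These instances are pairwise distinct, because $w$ is the only open point on marked lines of both colours.

We compare $(e,x',y')$ with the three no-instances
\begin{equation}\label{eq:three}
(x'+u,\,y'),\qquad (x',\,y'+v),\qquad (x',\,y'),
\end{equation}
in which the set of marked lines through $w$ is $\{u\}$, $\{v\}$ and $\emptyset$, respectively. The point $w$ is open in all four instances, and $u$ and $v$ have no other common point. So no single variable is affected by both $u$ and $v$. If we add the first two instances in~\eqref{eq:three} and subtract the third, we therefore reproduce the value of every variable in the yes-instance. Our matrix is a smoothed version of this signed combination.

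\subsection{Definition of the Matrix}\label{sec:matrix}

For a set $L$ of lines, let $\Hs_L=(\mathbb R^2)^{\otimes L}$, with standard basis indexed by the markings of $L$. Each factor also has the orthonormal basis
\[
\ket{\hat0}=\sqrt{1-p}\,\ket0+\sqrt p\,\ket1,\qquad \ket{\hat1}=\sqrt p\,\ket0-\sqrt{1-p}\,\ket1.
\]
The \emph{Fourier basis} of $\Hs_L$ consists of the vectors $\ket{\hat S}$ for $S\subseteq L$, which have the factor $\ket{\hat1}$ on $S$ and $\ket{\hat0}$ elsewhere. In any of these spaces we write $\ket\omega$ for the Fourier vector of the empty set. Its squared coordinates give the distribution in which each line is marked independently with probability $p$. We write $[\,\cdot\,]$ for the indicator of a condition, and $\preceq$ for the positive semidefinite order.

\paragraph{Restrictions.}
Fix $e=(u,w,v)$. Let $R_0,R_u\colon\Hs_U\to\Hs_{U\setminus U_w}$ take the inner product, on the factor $\Hs_{U_w}$, with the empty marking and with the marking $\{u\}$, respectively. Define $R_0,R_v\colon\Hs_V\to\Hs_{V\setminus V_w}$ in the same way. In accordance with~\eqref{eq:three}, put
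\[
T_1=R_u\otimes sR_0,\qquad T_2=sR_0\otimes R_v,\qquad T_3=-\,sR_0\otimes sR_0.
\]

\paragraph{Smoothing.}
Let $\varphi(t)=\max\{0,1-t^2\}$. For a set $S$ of red lines, let $t_v(S)$ be the number of lines in $S$ that meet $v$. Define an operator $A_{w,v}$ on $\Hs_{U\setminus U_w}$ by
\[
A_{w,v}\ket{\hat S}=a_v(S)\ket{\hat S},\qquad a_v(S):=\varphi\big(t_v(S)/\tau\big)\,\varphi\big(|S|/D\big).
\]
Define $B_{w,u}$ on $\Hs_{V\setminus V_w}$ by exchanging the colours. Both are symmetric, have norm $1$ and fix $\ket\omega$. Put
\[
\alpha_e:=A_{w,v}\otimes B_{w,u},\qquad \Gamma_e:=\alpha_e(T_1+T_2+T_3).
\]

\paragraph{The Matrix.}
Call a marking \emph{good} if every point lies on at most $\Lambda$ marked lines of each colour. Let $G$ be the projector onto the good markings in $\Hs_U\otimes\Hs_V$. We obtain $\Gamma$ by stacking the matrices $\Gamma_eG$ for $e\in E'$. Row $(x',y')$ of block $e$ stands for the yes-instance $(e,x',y')$, and column $(x,y)$ stands for the no-instance $(x,y)$. The rows and columns of all other inputs are zero.

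\begin{claim}\label{clm:norm}
$\|\Gamma\|^2\geq Kq/128$.
\end{claim}
\begin{proof}
Fix $e\in E'$, and mark each line that avoids $w$ independently with probability $p$. Let $\gamma_1,\gamma_2,\gamma_3$ be the probabilities that the three markings in~\eqref{eq:three} are good. Exactly $q$ lines pass through $w$, so
\[
\bra\omega\Gamma_eG\ket\omega=\bra\omega(T_1+T_2+T_3)G\ket\omega=s^2(1-p)^{q/2}(\gamma_1+\gamma_2-\gamma_3).
\]
All three markings are good unless some point lies on at least $\Lambda$ lines of one colour that are marked in $(x',y')$. This has probability at most $2Kq\binom{q/2}{\Lambda}p^\Lambda\leq2Kq\cdot2^{-\Lambda}=1/4$. Hence $\gamma_1+\gamma_2-\gamma_3\geq1/2$. Since $(1-p)^{q/2}\geq1/2$, we get $\|\Gamma_eG\ket\omega\|\geq1/(4q)$. The claim follows by summing the squares over the at least $Kq^3/8$ triples in $E'$.
\end{proof}

\paragraph{The Effect of a Query.}
Fix a variable, and let $\Delta$ be its difference matrix. If the variable belongs to a line, consider the event that the line is marked. If it belongs to a point, consider the event that the point is closed. Let $P$ and $P'$ be the diagonal projectors onto this event among the columns and among the rows. Then
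\[
\Gamma\circ\Delta=P'\Gamma(1-P)+(1-P')\Gamma P,\qquad P'\Gamma-\Gamma P=P'\Gamma(1-P)-(1-P')\Gamma P.
\]
The two summands occupy disjoint rows and disjoint columns, so these two matrices have the same norm.

Within block $e$, write $P_0$ for the restriction of $P'$. Let $P_1,P_2,P_3$ be the diagonal projectors onto those $(x',y')$ for which the event holds in the first, second and third instance of~\eqref{eq:three}. Then $T_iP=P_iT_i$, and so
\[
P_0\Gamma_e-\Gamma_eP=C'_e+C''_e,\qquad
C'_e:=\sum_{i=1}^3(P_0-P_i)\alpha_eT_i,\qquad C''_e:=\sum_{i=1}^3[P_i,\alpha_e]T_i,
\]
where $[P_i,\alpha_e]=P_i\alpha_e-\alpha_eP_i$. We call $C'_e$ the \emph{mismatch} and $C''_e$ the \emph{drift}. These operators make sense for every $e\in E$. As $G$ commutes with $P$, we obtain
\begin{equation}\label{eq:split}
\|\Gamma\circ\Delta\|^2\leq2\max_{\psi}\left(\sum_{e\in E}\|C'_e\psi\|^2+\sum_{e\in E}\|C''_e\psi\|^2\right),
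\end{equation}
where $\psi$ ranges over the unit vectors with $G\psi=\psi$. Fix such a $\psi$. The construction treats both colours alike, so for line variables it suffices to bound each sum for one colour. Both bounds use the following.

\begin{observation}\label{obs:two}
If $S\subseteq U$ has more than $2D$ lines, then at most one point $w$ satisfies $|S\setminus U_w|<D$.
\end{observation}
Indeed, if $w$ and $w^*$ were two such points, then $|S|\leq|S\setminus U_w|+|S\setminus U_{w^*}|+|U_w\cap U_{w^*}|\leq2D$.

\subsection{Bounding the Mismatch}\label{sec:mismatch}

\begin{lemma}\label{lem:mismatch}
The sum $\sum_{e\in E}\|C'_e\psi\|^2$ is $O(\kappa^2/q)$ for a line variable and $O(1/\kappa)$ for a point variable.
\end{lemma}
\begin{proof}
Let $e=(u,w,v)$. Say that the queried variable is \emph{on the blue side} of $e$ if it is $y_v$, or if it is $z_{w'}$ for some $w'\in v\setminus\{w\}$. Define the red side symmetrically. No variable is on both sides, since $u\cap v=\{w\}$.

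If the variable is on neither side, then $P_0=P_1=P_2=P_3$ and $C'_e=0$. This includes the variable $z_w$, because $w$ is open in all four instances. If it is on the blue side, then $P_0=P_2$ and $P_1=P_3$. With $\partial_u:=R_u-sR_0$, this gives
\[
C'_e=(P_0-P_1)\,\alpha_e\,(\partial_u\otimes sR_0),\qquad\text{so}\qquad \|C'_e\psi\|^2\leq s^2\|(A_{w,v}\partial_u\otimes1)\psi\|^2.
\]
By symmetry it suffices to sum over the triples that have the variable on their blue side.

Fix $w$ and $v$. The operator $\sum_{u\in U_w}\partial_u^\top\partial_u$ acts only on the factor $\Hs_{U_w}$, and its norm is at most $2+2s^2|U_w|\leq4$. It annihilates $\ket\omega\in\Hs_{U_w}$, because $(\bra1-s\bra0)\ket{\hat0}=0$. It is therefore at most $4$ times the projector onto the Fourier vectors with $S\cap U_w\neq\emptyset$. Consequently
\[
\sum_{u\in U_w}\partial_u^\top A_{w,v}^2\,\partial_u\preceq4M_{w,v},
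\]
where $M_{w,v}$ projects onto the vectors $\ket{\hat S}\in\Hs_U$ that satisfy
\begin{equation}\label{eq:cond}
S\cap U_w\neq\emptyset,\qquad t_v(S\setminus U_w)<\tau,\qquad |S\setminus U_w|<D.
\end{equation}
All these projectors are diagonal in the same basis. So our sum is at most $4s^2$ times the largest number of relevant pairs $(w,v)$ for which a single set $S$ satisfies~\eqref{eq:cond}.

For the variable $y_v$, the relevant pairs are $(w,v)$ with $w\in v$. The sets $U_w$ for $w\in v$ are pairwise disjoint. If $j\geq1$ of these pairs satisfy~\eqref{eq:cond}, then each of them has $j-1\leq t_v(S\setminus U_w)<\tau$. Hence $j\leq\tau$, and the sum is $O(\tau/q)=O(\kappa^2/q)$.

For the variable $z_{w'}$, the relevant pairs have $w,w'\in v$ and $w\neq w'$, so $w$ determines $v$. If $|S|\leq2D$, then at most $2DK$ points $w$ satisfy the first condition in~\eqref{eq:cond}. Otherwise at most one satisfies the third, by Observation~\ref{obs:two}. The sum is thus $O(DK/q)=O(1/\kappa)$.
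\end{proof}

\subsection{Bounding the Drift}\label{sec:drift}

We begin with an estimate for one commutator. For $L\subseteq U\setminus U_w$, let $\Pi_L$ be the projector on $\Hs_{U\setminus U_w}$ onto the markings in which no line of $L$ is marked.

\begin{claim}\label{clm:comm}
Let $\eta=p\cdot t_v(L)$, and suppose that $p|L|\leq1$. For $S\subseteq U$, put $S_0=S\setminus(U_w\cup L)$ and
\begin{equation}\label{eq:delta}
\delta_{w,v}(S):=\frac{\eta}{\tau^4}+\frac{\eta}{\tau^3}\min\{t_v(S_0),\tau\}\,\big[|S_0|<D\big]+\frac{p|L|}{D^2}.
\end{equation}
Then $[\Pi_L,A_{w,v}]^\top[\Pi_L,A_{w,v}]\preceq O(1)\cdot\sum_{S\subseteq U\setminus U_w}\delta_{w,v}(S)\ket{\hat S}\bra{\hat S}$.
\end{claim}
\begin{proof}
Both operators in the commutator are block diagonal, with one block $\Hs_L$ for each value of $S_0$. On such a block, $\Pi_L$ is the projector onto the unit vector $\theta=\ket0^{\otimes L}$. For a symmetric matrix $A$ and any real $c$ we have
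\[
\|[\theta\theta^\top,A]\|=\|(1-\theta\theta^\top)A\theta\|\leq\|(A-c)\theta\|.
\]
Since $\ket0=\sqrt{1-p}\,\ket{\hat0}+\sqrt p\,\ket{\hat1}$, the squared Fourier coefficients of $\theta$ give the distribution of a random set $X\subseteq L$ that contains each line independently with probability $p$. Taking $c=a_v(S_0)$, we see that the squared norm of the commutator on this block is at most
\[
\mathbb E\big(a_v(S_0)-a_v(S_0\cup X)\big)^2.
\]
Write $t=t_v(S_0)$ and $\xi=t_v(X)$. If $t\geq\tau$ or $|S_0|\geq D$, then both values of $a_v$ are zero. Otherwise we use that $0\leq\varphi(a)-\varphi(b)\leq\min\{b^2-a^2,\,2(b-a)\}$ for $0\leq a\leq b$, and get
\[
0\leq a_v(S_0)-a_v(S_0\cup X)\leq\frac{\xi^2+2t\xi}{\tau^2}+\frac{2|X|}{D}.
\]
The variables $\xi$ and $|X|$ are binomial, with means $\eta\leq1$ and $p|L|\leq1$. Hence $\mathbb E\xi^2$ and $\mathbb E\xi^4$ are $O(\eta)$, and $\mathbb E|X|^2=O(p|L|)$. The claim follows by squaring and using $t^2\leq\tau t$.
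\end{proof}

\begin{lemma}\label{lem:drift}
The sum $\sum_{e\in E}\|C''_e\psi\|^2$ is $O(k\kappa^2/q)$ for a line variable and $O(k/\kappa)$ for a point variable.
\end{lemma}
\begin{proof}
For the variable $x_\ell$, put $L=\{\ell\}\setminus U_w$. Each $P_i$ is then either a scalar or $(1-\Pi_L)\otimes1$.

For the variable $z_{w'}$, put $L=U_{w'}\setminus U_w$. Now $P_i=r_i\otimes b_i$, where the projectors $r_i$ and $b_i$ express that $w'$ lies on a marked red line and on a marked blue line. Each $r_i$ is either a scalar or $1-\Pi_L$, and
\[
[P_i,\alpha_e]=[r_i,A_{w,v}]\otimes b_iB_{w,u}+A_{w,v}r_i\otimes[b_i,B_{w,u}].
\]
The factors $b_iB_{w,u}$ and $A_{w,v}r_i$ have norm at most $1$, and the second summand is handled like the first with the colours exchanged. In both cases it thus suffices to bound
\[
\Sigma:=\sum_{e\in E}\sum_{i=1}^3\big\|([\Pi_L,A_{w,v}]\otimes1)\,T_i\,\psi\big\|^2.
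\]

Fix $w$ and $v$, and sum over $u\in U_w$. The commutator does not depend on $u$. On the red factor $\Hs_{U_w}$ we have $\sum_uR_u^\top R_u\preceq1$ and $\sum_us^2R_0^\top R_0\preceq1$. On $\Hs_V$ we have $s^2R_0^\top R_0\preceq s^2$, and $R_v^\top R_v$ is at most the projector onto $y_v=1$. Together with Claim~\ref{clm:comm}, this bounds $\Sigma$ by a quadratic form that is diagonal in the basis $\ket{\hat S}\otimes\ket y$. Since $G\psi=\psi$, we conclude that
\[
\Sigma=O\left(\max_{S,\,y}\ \sum_{v\in V}\sum_{w\in v}\nu_v\,\delta_{w,v}(S)\right),\qquad \nu_v:=y_v+s^2,
\]
where $S$ ranges over the subsets of $U$, and $y$ over the markings with at most $\Lambda$ marked lines through each point.

Fix $S$ and $y$, and give each pair $(w,v)$ with $w\in v$ the weight $\nu_v$. The values $\nu_v$ of the blue lines through any one point sum to at most $\Lambda+1=O(k)$. Hence the total weight is
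\begin{enumerate}
\item[(i)] $O(k)$ for the pairs with a given $w$, and thus $O(kKq)$ for all pairs;
\item[(ii)] $O(kK)$ for the pairs in which $v$ contains a given point;
\item[(iii)] $O(kK^2)$ for the pairs in which $v$ meets a given red line.
\end{enumerate}

\emph{The variable $x_\ell$.} Here $|L|\leq1$, and $\eta=0$ unless $v$ meets $\ell$. By~\eqref{eq:delta}, (iii) and (i),
\[
\Sigma=O\left(kp\left(\frac{K^2}{\tau^2}+\frac{Kq}{D^2}\right)\right)=O(k\kappa^2/q).
\]

\emph{The variable $z_{w'}$.} Here $\eta\leq p|L|\leq1/2$. By (i), the last term of~\eqref{eq:delta} contributes $O(kKq/D^2)=O(k/\kappa)$. By (ii), the first two terms contribute $O(kK/\tau^2)=O(k/\kappa)$ over the pairs with $w'\in v$.

For the remaining pairs we have $\eta\leq K/q$, because each of the $K$ points of $v$ is joined to $w'$ by at most one line. By (i), the first term of~\eqref{eq:delta} then contributes $O(kK^2/\tau^4)=O(k/\kappa^2)$. For the second term, put $S'=S\setminus U_{w'}$, so that $S_0=S'\setminus U_w$. We claim that
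\[
\sum_{v\in V}\sum_{w\in v}\nu_v\min\{t_v(S'),\tau\}\,\big[|S'\setminus U_w|<D\big]=O(kK^2D).
\]
If $|S'|\leq2D$, this follows by applying (iii) to each line of $S'$. Otherwise at most one $w$ contributes, by Observation~\ref{obs:two}, and the sum is $O(k\tau)$ by (i). As $t_v(S_0)\leq t_v(S')$, the second term contributes
\[
O\left(\frac{K}{q\tau^3}\cdot kK^2D\right)=O\big(k\kappa^{9+8-12-6}\big)=O(k/\kappa).\qedhere
\]
\end{proof}

Substituting Lemmas~\ref{lem:mismatch} and~\ref{lem:drift} into~\eqref{eq:split} gives the two upper bounds of Lemma~\ref{lem:adversary}, and Claim~\ref{clm:norm} gives the lower bound on $\|\Gamma\|$. This completes the proofs of Lemma~\ref{lem:construction} and of Theorems~\ref{thm:main} and~\ref{thm:lattice}.

\section{Concluding Remarks}\label{sec:conclusion}

We showed that dynamic programming over subsets, unlike exhaustive search and backtracking, cannot be sped up quadratically by a quantum algorithm that treats the costs as a black box. This does not give a time lower bound for any concrete problem. An algorithm that inspects its input may do much better, as the recent subexponential algorithms for the traveling salesperson problem with small weights illustrate~\cite{Gaspers}.

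We have not determined the exponent of \textsc{Path in the Hypercube}. Our base is only slightly larger than $\sqrt2$, and we did not optimize the constants. By Lemma~\ref{lem:packing}, set systems with $H/\sqrt N=2^{cM}$ give $\varepsilon=\Omega(c^2)$ for small $c$, and ours have $c=1/162-o(1)$. It would be interesting to know how large $c$ can be.

There are two evident places to look for an improvement. First, Lemma~\ref{lem:adversary} gains a factor of about $K^{1/6}$ over unstructured search, whereas nested Grover search on our inputs pays an extra factor of about $K^{1/2}$. Second, our encoding spends many levels on writing and filling registers. This cost would largely disappear if the point-line incidences could be replaced by the inclusions between levels of the hypercube. Our estimates do not apply to that geometry, because they use that two points lie on at most one common line.

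\section{AI Disclosure}
The results and the text of this paper were produced by an AI model. None of the proofs relies on a computer calculation.

\end{document}
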